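# The invariant field of the alternating group in characteristic two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $k$ be a field of characteristic $2$ and let the alternating group $A_n$, $n\ge3$, permute the variables of $k(x_1,\dots,x_n)$. We show that the invariant field has a purely inseparable extension which is purely transcendental over $k$. We deduce that the invariant field is retract rational, and we write down a generic polynomial for $A_n$ over $k$ with $n$ parameters. This solves the generic polynomial problem for all alternating groups in characteristic $2$.

## Introduction

All fields in this paper have characteristic $2$ unless stated otherwise. We fix a field $k$ and an integer $n\ge 3$, and put
$$\mathcal S=k(x_1,\dots,x_n)^{S_n},\qquad \mathcal A=k(x_1,\dots,x_n)^{A_n}.$$
The field $\mathcal S$ is *rational*, that is, purely transcendental over $k$, and the general polynomial of degree $n$ parametrises all $S_n$-extensions. Noether's problem asks whether $\mathcal A$ is rational. Its original purpose was to parametrise all $A_n$-extensions in the same way. For that purpose weaker properties suffice, and they lead to the following problems, which can be posed in any characteristic.

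**(A)** Does $A_n$ have a generic polynomial over $k$?

**(B)** Is $\mathcal A$ retract rational over $k$?

The definitions are recalled in Subsection 1.4. Over infinite fields the two problems are equivalent, by work of Saltman and DeMeyer; see [Sa1], [Sa2] and [JLY, Ch. 5].

The cases $n\le4$ are classical, and Maeda [Ma] proved that $\mathcal A$ is rational for $n=5$. In characteristic $2$, isolated further cases follow from exceptional isomorphisms such as $A_8\cong{\rm GL}_4(\mathbb F_2)$. For general $n$ the known results are partial. In characteristic $0$, Mestre [Mes] constructed pencils of polynomials whose discriminant is constant modulo squares, and Plans [P] used them to reduce odd $n$ to $n-1$. Bogomolov and Petrov [BP] showed that unramified cohomology gives no obstruction. Merkurjev [Mer] studied retract rationality one prime at a time. To our knowledge, (A) and (B) had not been answered for all $n$ over any field.

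We answer both positively, for every $n$ and every field of characteristic $2$. We do not prove that $\mathcal A$ is rational or stably rational, and the method says nothing about other characteristics.

The approach comes from Tange's proof [T] that the Zassenhaus variety of a reductive Lie algebra is rational. He passes to the Galois covering of the regular semisimple locus and untwists a Frobenius twist. The variety is then given by Artin–Schreier equations $\chi_i=\lambda_i^p-\lambda_i$ whose left-hand sides are coordinates, so that they can be eliminated.

In our situation the Galois covering is the one attached to ${\rm GL}_n$, from roots to coefficients, and $\mathcal A/\mathcal S$ is the Artin–Schreier extension given by Berlekamp's discriminant. The new point is that, after a suitable *partial* Frobenius twist, this discriminant becomes a coordinate.

To find the coordinate we use pencils with triple ramification points, as Mestre does. The local condition we impose is the pseudo-tameness of Sugiyama and Yasuda [SY]. The device of varying a polynomial while keeping its derivative fixed also appears in work on the Möbius function [CCG], [SS].

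Section 1 collects the elementary facts that we need. Section 2 constructs the pencils, computes their discriminant, and produces the rational extension of $\mathcal A$. Section 3 solves (A) and (B) and gives an application to local approximation.

## 1. Preliminaries

For a field $K$ we write $\overline K$ for an algebraic closure, and we put $\wp(z)=z^2+z$. Two elements of $K$ are called *equivalent*, written $\sim$, if their difference lies in $\wp(K)$.

### 1.1. The Frobenius twist

For $f\in K[x]$ let $f^{(4)}$ be obtained by raising the coefficients to the fourth power. Suppose that $f$ is monic and separable, and let $\theta$ be the class of $x$ in $K[x]/(f)$. The characteristic polynomial of $\theta^4$ is $f^{(4)}$, which is again separable. So $\theta^4$ generates the algebra, and
$$K[x]/(f^{(4)})\cong K[x]/(f).\tag{1}$$

### 1.2. Berlekamp's discriminant

Let $f\in K[x]$ be monic and separable with roots $x_1,\dots,x_m$. Following [Be], put
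$$\delta=\sum_{i<j}\frac{x_i}{x_i+x_j},\qquad \Delta(f)=\wp(\delta)=\sum_{i<j}\frac{x_ix_j}{(x_i+x_j)^2}\in K .$$
Interchanging $x_i$ and $x_{i+1}$ replaces $\delta$ by $\delta+1$. Hence $\mathcal A=\mathcal S(\delta)$.

Under Artin–Schreier theory, the class of $\Delta(f)$ in $K/\wp(K)$ corresponds to the sign character of the Galois action on the roots. This class therefore depends only on the étale algebra $K[x]/(f)$, and we call it the *discriminant* of that algebra. It vanishes exactly when the Galois group acts by even permutations. We also have
$$\Delta(f_1f_2)\sim\Delta(f_1)+\Delta(f_2),\qquad \Delta(x^2+px+q)=q/p^2 .\tag{2}$$

If $K$ is algebraically closed, then $K[[s]]=\wp(K[[s]])$ by Hensel's lemma. The next lemma lets us compute discriminants place by place.

**Lemma 1.** *Let $F$ be a field and $w\in F(t)$. Assume that $w\sim0$ in the completion of $\overline F(t)$ at every point of $\mathbb P^1(\overline F)$. Then $w\sim d$ in $F(t)$ for some $d\in F$. If $w$ is regular at $t=0$, one can take $d=w(0)$.*

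*Proof.* The projective line over $\overline F$ has no nontrivial connected unramified covering, so $w=\wp(g)$ with $g\in\overline F(t)$. Since $g$ is separable over $F(t)$, it lies in $F^{\rm sep}(t)$.

The map $\sigma\mapsto\sigma(g)+g$ is a continuous character ${\rm Gal}(F^{\rm sep}/F)\to\mathbb F_2$. So it equals $\sigma\mapsto\sigma(z)+z$ for some $z\in F^{\rm sep}$. Then $g+z\in F(t)$, $d=\wp(z)\in F$ and $w=d+\wp(g+z)$.

If $w$ is regular at $0$, then so is $g+z$, and evaluation gives $w(0)\sim d$ in $F$. ∎

### 1.3. Hasse derivatives

For a rational function $f$ define $f^{[j]}$ by $f(x+u)=\sum_jf^{[j]}(x)u^j$. Thus $f^{[1]}=f'$. In characteristic $2$ we have
$$f''=0,\qquad (g^2)^{[2]}=(g')^2,\qquad f^{[3]}=(f')^{[2]} .$$
In particular,
$$f'=b^2\ \Longrightarrow\ f^{[3]}=(b')^2.\tag{3}$$
If $q$ is a polynomial in $x^2$, then $q'=0$, so
$$(fq)^{[2]}=f^{[2]}q+fq^{[2]}.\tag{4}$$

### 1.4. Generic polynomials and retract rationality

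A monic separable polynomial $P\in k(t_1,\dots,t_N)[x]$ is *generic* for a finite group $G$ over $k$ if the following two conditions hold.

- Its Galois group is $G$.
- For every infinite field $K\supseteq k$, every Galois extension of $K$ with group $G$ is the splitting field of a specialisation of $P$ at a point of $K^N$.

A field extension of $k$ is *retract rational* if it is the field of fractions of a finitely generated $k$-algebra $A$ with the following property: the identity of $A$ factors, as a homomorphism of $k$-algebras, through a localisation $k[t_1,\dots,t_N][1/e]$ of a polynomial ring.

## 2. Rationality

Put $r=\lfloor (n-1)/2\rfloor\ge1$, so that $n=2r+1$ or $n=2r+2$. Let $B$ be the variety of pairs of polynomials $(b,h)$ such that

- $b$ and $h$ have degree $r$, and $bh$ is separable;
- $h$ is monic, and $b$ is monic if $n$ is odd.

For both parities of $n$, $B$ is a nonempty open subset of $\mathbb A^{n-1}$ defined over $\mathbb F_2$. We denote the leading coefficient of $b$ by $b_0$.

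Given a field $F$ and $(b,h)\in B(F)$, we consider the monic polynomials $f\in F[x]$ of degree $n$ that satisfy
$$f'=b^2\qquad\text{and}\qquad b\mid (fh^2)^{[2]}.\tag{5}$$
Let $V$ be the space of polynomials in $F[x^2]$ of degree at most $2r$ in $x$. Let $V_0\subset V$ consist of those of degree less than $2r$. Then $\dim V_0=r$ and $V=V_0\oplus Fh^2$.

**Lemma 2.** *The linear map $V\to F[x]/(b)$, $q\mapsto(qh^2)^{[2]}$, has kernel $Fh^2$. Hence it restricts to an isomorphism on $V_0$.*

*Proof.* We may assume that $F$ is algebraically closed. Write $q=g^2$ with $\deg g\le r$. The derivative $(gh)'$ is a polynomial in $x^2$ of degree at most $2r-2$. So $(gh)'=w^2$ with $\deg w<r$, and $(qh^2)^{[2]}=w^4$.

Since $b$ is separable of degree $r$, it divides $w^4$ only if $w=0$, that is, only if $g'h=gh'$. As $h$ is separable, this holds exactly when $g\in Fh$. ∎

Put $f_*=xb^2$ if $n$ is odd, and $f_*=x^n+xb^2$ if $n$ is even. The monic polynomials of degree $n$ with derivative $b^2$ are the elements of $f_*+V$. By Lemma 2, there is a unique solution $f_0$ of (5) in $f_*+V_0$, and all solutions are given by
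$$f_t=f_0+t\,h^2 .$$
Here $t$ is the coefficient of $x^{2r}$ in $f_t$. By Cramer's rule the coefficients of $f_0$ are regular functions on $B$, defined over $\mathbb F_2$.

A multiple root of $f_t$ is a root of $b$, and $h$ does not vanish at the roots of $b$. So $f_t$ is separable for all but finitely many $t$.

**Lemma 3.** *Let $(b,h)$ be the generic point of $B$ over $k$, let $t$ be an indeterminate, and put $E=k(B)(t)$. Then the $n$ non-leading coefficients of $f_t$ are algebraically independent over $k$. The field they generate contains $E^4$.*

*Proof.* Write $f=f_t$, and let $K$ be the field generated over $k$ by its coefficients. Then $t\in K$. The field $K_1$ generated over $K$ by the coefficients of $b$ satisfies $K_1^2\subseteq K$, because $b^2=f'$.

Consider the linear system
$$f^{[2]}q+fq^{[2]}\equiv0\pmod b,\qquad q\in V .$$
It is defined over $K_1$, and $q=h^2$ is a solution by (4) and (5). Let $q$ be any solution, and let $\beta$ be a root of $b$. The vector $(f^{[2]}(\beta),f(\beta))$ is nonzero, since $f$ is separable. It is orthogonal to both $(q(\beta),q^{[2]}(\beta))$ and $(h^2(\beta),(h^2)^{[2]}(\beta))$. These two vectors are therefore proportional, which by (4) means that $(qh^2)^{[2]}(\beta)=0$.

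By Lemma 2, $q$ is a scalar multiple of $h^2$. So $h^2$ is the unique monic solution, and it lies in $K_1[x]$. Thus $E^2\subseteq K_1$ and $E^4\subseteq K$. Since $E$ has transcendence degree $n$ over $k$, so has $K$. ∎

From now on we identify the field $K$ of this proof with $\mathcal S$, and the roots of the generic $f_t$ with $x_1,\dots,x_n$.

For $(b,h)\in B$ define
$$c=\sum_{b(\beta)=0}\frac{h'(\beta)^3}{h(\beta)\,b'(\beta)^2}+\varepsilon,\qquad
\varepsilon=\begin{cases}0&\text{if $n$ is odd,}\\ (r+1)\,b_0^{-4}&\text{if $n$ is even.}\end{cases}\tag{6}$$
This expression is symmetric in the roots of $b$, so it is a regular function on $B$ defined over $\mathbb F_2$.

**Lemma 4.** *Neither $c$ nor the ordinary discriminant of $f_0$ vanishes identically on $B$.*

*Proof.* We work over $\overline{\mathbb F}_2$. Fix $b$, a root $\beta_1$ of $b$, and a monic $h_1$ of degree $r-1$ such that $bh_1$ is separable. Take $h=(x+\gamma)h_1$ and regard $c$ as a rational function of $\gamma$. At $\gamma=\beta_1$ we have $h(\beta_1)=0$ and $h'(\beta_1)=h_1(\beta_1)\neq0$. So the term of (6) indexed by $\beta_1$ has a pole there, while the other terms are regular. Hence $c\ne0$.

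Next take a separable solution $f$ of (5) for some $(b,h)$. Conditions (5) are preserved when $b$, $h$ and $f$ are all translated by $x\mapsto x+a$. The coefficient of $x^{2r}$ in $f(x+a)$ is $f^{[2r]}(a)$. This polynomial in $a$ is nonconstant, since its linear coefficient is $b_0^2$. Choosing $a$ to be one of its roots gives a point of $B$ at which $f_0$ is separable. ∎

The following proposition shows that the discriminant is linear along our pencils.

**Proposition.** *Let $F$ be a field and $(b,h)\in B(F)$. Then there is $d\in F$ such that*
$$\Delta(f_t)\sim c\,t+d\qquad\text{in }F(t).$$
*If $f_0$ is separable, one can take $d=\Delta(f_0)$.*

*Proof.* By Lemma 1 we may assume that $F$ is algebraically closed, and it suffices to prove $\Delta(f_t)\sim ct$ in every completion of $F(t)$. In each case we write the completion as $F((s))$ and put $O=F[[s]]$.

*Finite points.* Let $t=\tau+s$ with $\tau\in F$. A multiple root $\beta$ of $f_\tau$ is a root of $b$. By (4) and (5) we have $f_\tau^{[2]}(\beta)h(\beta)^2=0$, so $f_\tau^{[2]}(\beta)=0$. By (3) we have $f_\tau^{[3]}(\beta)=b'(\beta)^2\ne0$. So $\beta$ has multiplicity exactly $3$.

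By Hensel's lemma, $f_t$ factors over $O$ into linear and cubic polynomials. Each cubic factor is Eisenstein in $x+\beta$, because $f_t(\beta)=s\,h(\beta)^2$. A cubic extension of $F((s))$ is tamely ramified, hence cyclic. So the Galois group acts on the roots of $f_t$ by even permutations, and $\Delta(f_t)\sim0$. Also $ct\in O$, so $ct\sim 0$.

*The point at infinity.* Let $s=1/t$. The roots of $f_t$ are those of $h^2+sf_0$.

Let $\gamma$ be a root of $h$. Put $u=x+\gamma$ and write $h=uh_1$. Hensel's lemma gives
$$u^2h_1^2+sf_0=(u^2+pu+q)\,G,\qquad p,q\in sO,\quad G\equiv h_1^2\pmod s .$$
Modulo $(s^2,u^2)$ we have $h_1^2\equiv h'(\gamma)^2$ and $f_0\equiv f_0(\gamma)+b(\gamma)^2u$. Comparing coefficients gives
$$q\equiv s\,\frac{f_0(\gamma)}{h'(\gamma)^2},\qquad p\equiv s\,\frac{b(\gamma)^2}{h'(\gamma)^2}\pmod{s^2}.$$
Since $b(\gamma)\neq0$, the discriminant of this quadratic factor is
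$$\frac q{p^2}\in t\,\frac{f_0(\gamma)h'(\gamma)^2}{b(\gamma)^4}+O .$$

These factors account for $2r$ roots. If $n$ is odd, the remaining factor is linear. If $n$ is even, put $u=1/x$. Then
$$u^n(h^2+sf_0)(1/u)=u^2(1+\cdots)^2+s(1+b_0^2u+\cdots).$$
The same computation yields a quadratic factor with discriminant in $t\,b_0^{-4}+O$. Its roots are the inverses of the remaining two roots of $f_t$.

By (2) we obtain $\Delta(f_t)\sim c_1t$, where
$$c_1=\sum_{h(\gamma)=0}\frac{f_0(\gamma)h'(\gamma)^2}{b(\gamma)^4}+\begin{cases}0&\text{if $n$ is odd,}\\ b_0^{-4}&\text{if $n$ is even.}\end{cases}\tag{7}$$

*Comparison of $c_1$ and $c$.* We apply the residue theorem to
$$\omega=\frac{f_0\,(h')^3}{h\,b^4}\,dx .$$
Its residues at the roots of $h$ are the terms of the sum in (7).

The coefficient of $dx$ has degree at most $n-2r-3$. So the residue at infinity is $0$ if $n$ is odd. If $n$ is even, it is $r^3b_0^{-4}=r\,b_0^{-4}$.

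Let $\beta$ be a root of $b$ and put $u=x+\beta$. Write $\omega=\psi\cdot h(h')^3\cdot b^{-4}\,dx$ with $\psi=f_0h^2/h^4$. Modulo $u^4$ the function $h^4$ is constant, and $\psi'=(b/h)^2$. Hence (3) and (5) give
$$\psi\equiv\psi(\beta)+\frac{b'(\beta)^2}{h(\beta)^2}\,u^3\pmod{u^4}.$$
The polynomial $h(h')^3$ has no $u^3$-term, because its derivative $(h')^4$ has no $u^2$-term. Finally, $b^4/u^4\equiv b'(\beta)^4\pmod{u^4}$. Therefore
$${\rm Res}_\beta\,\omega=\frac{h'(\beta)^3}{h(\beta)\,b'(\beta)^2}.$$
The residues sum to zero. Comparing with (6) and (7) gives $c_1=c$. ∎

**Theorem 1.** *The field $M=E(\delta)$ is an extension of $\mathcal A$ with $M^4\subseteq\mathcal A$, and $M$ is purely transcendental over $k$.*

*Proof.* By Lemma 3 we have $E^4\subseteq\mathcal S\subseteq E$. Since $\mathcal A=\mathcal S(\delta)$, it follows that $M^4\subseteq\mathcal A\subseteq M$.

By Lemma 4 and the Proposition, applied over $\mathbb F_2(B)$, there is $g\in\mathbb F_2(B)(t)$ with
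$$\Delta(f_t)=ct+\Delta(f_0)+\wp(g).\tag{8}$$
Put $y=\delta+g$. Then $M=k(B)(t,y)$ and $y^2+y=ct+\Delta(f_0)$. Since $c\ne0$, we can solve this equation for $t$. So $M=k(B)(y)$. This field has transcendence degree $n$ and is generated by $y$ and the $n-1$ coordinates of $B$. ∎

**Remarks.**

1. For $n=4$ the Proposition is easily checked by hand. Take $b=b_0x$ and $h=x+\gamma$, and put $e=b_0^2$. Then $f_t=x^4+ex^3+t(x+\gamma)^2$, with cubic resolvent $z^3+tz^2+e^2\gamma^2t$. The discriminant of the resolvent is $1+t^2/(e\gamma)^2\sim1+t/(e\gamma)$. This agrees with (6), which gives $c=1/(e\gamma)$.

2. Condition (5) says that $f/h^2$ has ramification index $3$ at the roots of $b$. All the wild ramification of this map is thereby placed in the fibre over $\infty$. So the discriminant double cover of the pencil has at most one branch point. A connected double cover of $\mathbb P^1$ with exactly one branch point exists only in characteristic $2$.

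## 3. Generic polynomials

For $a\in k$ define
$$P_a(x)=f_0(x)+\frac{y^2+y+a+\Delta(f_0)}{c}\;h(x)^2\ \in\ k(B)(y)[x].\tag{9}$$
Its $n$ parameters are $y$ and the free coefficients of $b$ and $h$. The polynomial $f_0$ is found by solving the $r$ linear equations in (5), and $c$ is given by (6).

**Theorem 2.**

(i) *The polynomial $P_a$ is separable and $\Delta(P_a)\sim a$. The Galois group of $P_0$ is $A_n$.*

(ii) *Let $K\supseteq k$ be an infinite field, and let $L$ be an étale $K$-algebra of degree $n$ with discriminant $a$. Then there is a Zariski dense set of points of $K^n$ at which $P_a$ specialises to a polynomial $f$ with $K[x]/(f)\cong L$.*

*In particular, $P_0$ is a generic polynomial for $A_n$ over $k$.*

*Proof.* (i) The polynomial $P_a$ is the image of $f_t$ under the embedding $k(B)(t)\to k(B)(y)$ given by
$$t\mapsto c^{-1}\big(\wp(y)+a+\Delta(f_0)\big).\tag{10}$$
So it is separable, and (8) gives $\Delta(P_a)\sim a$. For $a=0$ this embedding is the inclusion $E\subset M$ of Theorem 1. The polynomial $f_t$ has Galois group $A_n$ over $\mathcal A$, and a purely inseparable extension does not change the Galois group.

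(ii) Put $C=B\times\mathbb A^1$, and let $U\cong\mathbb A^n$ be the space of monic polynomials of degree $n$. Let $\pi:C\to U$ be the map $(b,h,t)\mapsto f_t$.

By Lemma 3 with $k=\mathbb F_2$, taking fourth powers defines a field homomorphism $\mathbb F_2(C)\to\mathbb F_2(U)$. It corresponds to a rational map $\sigma:U\dashrightarrow C$ over $\mathbb F_2$ with
$$\pi(\sigma(f))=f^{(4)} .$$
This identity shows that $\sigma$ is generically finite. So it is dominant, also after any extension of the base field.

Let $\rho:\mathbb A^n\dashrightarrow C$ be the dominant rational map $(b,h,y)\mapsto(b,h,t)$ defined by (10). Let $\Omega$ be a nonempty open subset of $\mathbb A^n_K$. Choose a nonempty open subset $C_0\subseteq C_K$ such that

- on $C_0$, the polynomials $f_0$ and $f_t$ are separable, $c$ does not vanish, and $g$ is regular;
- $\rho^{-1}(C_0)\subseteq\Omega$.

The second condition can be met because the complement of $\Omega$ has dimension less than $n$.

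The map which sends $\theta\in L$ to its characteristic polynomial $\chi_\theta$ is dominant, since over $\overline K$ it is the quotient map $\mathbb A^n\to\mathbb A^n/S_n$. As $K$ is infinite, there is $\theta\in L$ such that $\chi_\theta$ is separable and $\sigma(\chi_\theta)$ is defined and lies in $C_0$. Write $\sigma(\chi_\theta)=(b,h,t)$. Then $f_t=\chi_\theta^{(4)}$, so by (1)
$$K[x]/(f_t)\cong K[x]/(\chi_\theta)\cong L .$$
In particular $\Delta(f_t)\sim a$ in $K$. Now (8) shows that $ct+\Delta(f_0)+a=\wp(y)$ for some $y\in K$. The point $(b,h,y)$ lies in $\Omega$, and $P_a$ specialises there to $f_t$. This proves (ii).

Finally, a Galois extension of $K$ with group $A_n$ is the splitting field of an étale algebra of degree $n$ with discriminant $0$. So $P_0$ is generic. ∎

This answers (A). For infinite $k$, (B) follows from the equivalence quoted in the introduction. We give a direct proof, which also covers finite fields.

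**Theorem 3.** *The field $\mathcal A$ is retract rational over $k$.*

*Proof.* Formation of invariant rings commutes with extension of the base field, so we may assume that $k=\mathbb F_2$.

Put $N=M(x_1,\dots,x_n)$. This is a Galois extension of $M$ with group $A_n$. Let $z_1,\dots,z_n$ be new variables, permuted by $A_n$ in the same way as the $x_i$, and put $w_j=\sum_ix_i^{\,j}z_i$ for $0\le j<n$. The $w_j$ are invariant, and the Vandermonde matrix of the $x_i$ is invertible. So $N[z]=N[w]$ and $N[z]^{A_n}=M[w]$.

By Theorem 1 we have $N^4\subseteq\mathbb F_2(x_1,\dots,x_n)$. Define a ring homomorphism
$$\varphi:N[z]\to\mathbb F_2(x_1,\dots,x_n),\qquad \varphi(v)=v^4\ \ (v\in N),\qquad\varphi(z_i)=x_i .$$
It is $A_n$-equivariant, so it maps $M[w]$ into $\mathcal A$.

Put $A=\mathbb F_2[x_1,\dots,x_n]^{A_n}$, and let $\iota:A\to M[w]$ be induced by $x_i\mapsto z_i$. Then $\varphi\iota$ is the inclusion of $A$ in $\mathcal A$.

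By Theorem 1, $M$ is the field of fractions of a polynomial ring $R$ over $\mathbb F_2$. Since $A$ is finitely generated, there is a nonzero $e\in R$ with $\iota(A)\subseteq R[1/e][w]$. Since $R[1/e][w]$ is finitely generated, there is a nonzero $e_1\in A$ with $\varphi(R[1/e][w])\subseteq A[1/e_1]$. We obtain homomorphisms
$$A[1/e_1]\ \xrightarrow{\ \iota\ }\ R[w]\big[1/e,\,1/\iota(e_1)\big]\ \xrightarrow{\ \varphi\ }\ A[1/e_1]$$
whose composite is the identity. The middle term is the localisation of a polynomial ring at one element, and $A[1/e_1]$ has field of fractions $\mathcal A$. ∎

**Corollary.** *Let $K$ be a field of characteristic $2$, and let $K_1,\dots,K_m$ be its completions at pairwise inequivalent nontrivial absolute values. Let $a\in K$. For each $i$, let $L_i$ be an étale $K_i$-algebra of degree $n$ with discriminant $a$. Then there is an étale $K$-algebra $L$ of degree $n$ with discriminant $a$ such that $L\otimes_KK_i\cong L_i$ for all $i$.*

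*Proof.* Take $k=K$. By Theorem 2(i) there is a nonempty open subset $\Omega\subseteq\mathbb A^n_K$ on which $P_a$ is defined and separable, and on which $\Delta(P_a)=a+\wp(g_1)$ for a regular function $g_1$.

By Theorem 2(ii), $L_i$ is obtained by specialising $P_a$ at some point of $\Omega(K_i)$. By Krasner's lemma, all nearby points give the same algebra. Weak approximation in $\mathbb A^n$ provides a point of $\Omega(K)$ close to all these points, and we specialise $P_a$ there. ∎

**Remarks.**

1. Kang and Plans [KP, Thm. 1.1] proved the following. If ${\rm char}\,k=p$ and $\widetilde G$ is an extension of a finite group $G$ by $\mathbb Z/p$, then the invariant field of the regular representation of $\widetilde G$ is rational over that of $G$. Over an infinite field, retract rationality depends only on the stable isomorphism class [Sa2], and hence not on the chosen faithful representation. So Theorem 3 also gives generic polynomials for the double covers $2.A_n$ over every infinite field of characteristic $2$.

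2. The passage from $\mathcal A$ to $M$ is harmless for (A) and (B) because of (1): every étale algebra over an infinite field has generators which are fourth powers. It is not harmless for rationality, since a purely inseparable extension can change the birational type. Noether's problem for $A_n$ in its original form is therefore not decided by Theorem 1.
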